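\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thmA}{Theorem \ref{T:groups}}
\newtheorem*{thmB}{Theorem \ref{T:int}}
\newtheorem*{notation*}{Notation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\st}{\operatorname{st}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Ralg}{\mathbb{R}_{\mathrm{alg}}}
\newcommand{\eps}{\varepsilon}

\title{Definably compact groups are algebraic in an o-minimal expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study definably compact groups definable in an arbitrary o-minimal expansion $\mathcal R$ of a real closed field. We prove that $\mathcal R$ has an elementary extension with an o-minimal expansion in which every definably compact definably connected group $G$ is definably isomorphic to a linear algebraic group over the real algebraic numbers, namely the one whose real points form the Lie group $G/G^{00}$. No relation between $\mathcal R$ and the real field is assumed. The main tool is an integration theorem for o-minimal fields. A continuous definable $1$-form on a closed cube acquires a primitive in some o-minimal expansion of an elementary extension if and only if it satisfies a positivity condition on definable cycles.
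\end{abstract}

\maketitle

\section{Introduction}

Every compact Lie group is a linear algebraic group, by the theorems of Peter--Weyl and Chevalley. Much of the work on groups definable in o-minimal structures asks how much of this survives over an arbitrary real closed field.

Let $G$ be a definably compact definably connected group definable in an o-minimal expansion $\mathcal R$ of a real closed field $R$. The quotient $G/G^{00}$ is a compact Lie group of the same dimension \cite{BOPP,HPP1}, and it is elementarily equivalent to $G$ as a group \cite{HPP2}. If $G$ is abelian, then it has the torsion of a torus \cite{EO}, and Baro and Berarducci \cite{BB} showed that it is definably homeomorphic to a torus when $\dim G\neq4$. These results compare invariants of $G$ with those of an algebraic group, but they give no homomorphism from $G$ to one. For semialgebraic groups, Barriga obtained a partial homomorphism by strengthening a local theorem of Hrushovski and Pillay \cite{HP}.

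\begin{fact}[{\cite[Thm.~5.1]{Ba}}]\label{F:Barriga}
Suppose that $\mathcal R$ is a sufficiently saturated pure real closed field. Then some definable set $X\supseteq G^{00}$ admits a definable embedding into the $R$-points of an algebraic group of dimension $\dim G$, and this embedding and its inverse are local homomorphisms.
\end{fact}

Inside $\mathcal R$ one cannot hope for $X=G$. The group $[0,1)$ with addition modulo $1$ has no nontrivial semialgebraic representation, and an isomorphism from it onto $SO_2(R)$ requires the number $\pi$ and the sine function. So the question is whether $G$ becomes algebraic after the field is enlarged and functions are added \emph{without losing o-minimality}.

Over $\mathbb R$ the Pfaffian closure of Speissegger \cite{Sp} provides the missing functions; see also \cite{On}. Fornasiero and Servi \cite{FS} extended this construction to other fields, assuming that the new functions are already given in a definably complete Baire expansion. For abelian varieties there is the uniformization of Peterzil and Starchenko \cite{PS}, which is used in \cite{BEP} for structures compatible with $\mathbb R_{\mathrm{an},\exp}$. In each case the functions come from real analysis or are assumed to exist. This cannot cover all o-minimal fields by transfer: Hrushovski and Peterzil \cite{HPe} found one that satisfies a sentence false in every expansion of the real field.

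We answer the question with no hypothesis on $\mathcal R$.

\begin{thmA}
There is an o-minimal expansion $\mathcal S$ of an elementary extension of $\mathcal R$ in which every definably compact group $G$ has the following properties.
\begin{enumerate}[(i)]
\item $G$ has a faithful definable linear representation.
\item If $G$ is definably connected, then it is definably isomorphic to $H(S)$ for a linear algebraic group $H$ over $\Ralg$ with $H(\mathbb R)\cong G/G^{00}$.
\end{enumerate}
\end{thmA}

Thus in $\mathcal S$ the Lie quotient determines a definably compact definably connected group up to definable isomorphism, and every abelian one is a standard torus.

The proof requires integrating the invariant forms of $G$. We determine exactly which forms can be integrated. A $1$-form $\omega$ is \emph{unobstructed} if, whenever a linear combination of definable paths has zero boundary, the differential inequalities along these paths do not force its integral to be positive (Definition \ref{D:test}).

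\begin{thmB}
Let $\omega$ be a continuous $1$-form on $[0,1]^d$ definable in $\mathcal R$. Then $\omega$ has a primitive in some o-minimal expansion of an elementary extension of $\mathcal R$ if and only if it is unobstructed.
\end{thmB}

To prove this we introduce \emph{Rolle functions}, which are abstract primitives subject only to linear inequalities. They exist by a Hahn--Banach argument, in the spirit of Sullivan's duality between cycles and forms \cite{Su}. The possible values of a Rolle function form a convex set, and this gives existentially closed Rolle functions an intermediate value property. The main work is to deduce o-minimality when definable completeness is not available. We use Khovanskii's induction on the number of transcendental equations \cite{Kh}, but at each step we must prove Rolle's theorem on the new curves and show that they do not jump across gaps of the field. Our treatment of limit points plays the role that it has in the model completeness theorems of Gabrielov \cite{Ga} and Wilkie \cite{Wi}. That invariant forms are unobstructed follows from the halving argument of Hobby--Rice \cite{HR} and Alon--West \cite{AW}, carried out inside the group.

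The method needs the primitive to be continuous on a definably compact set. We do not treat improper integrals or groups that are not definably compact.

\subsection{The structure of the paper}
Section \ref{S:2} collects the facts that we quote. Rolle functions are introduced in Section \ref{S:3}. Section \ref{S:4} contains the induction. The integration theorem is deduced in Section \ref{S:5} and applied to groups in Section \ref{S:6}.

\begin{notation*}
We write $|\cdot|$ for the maximum norm. A point is \emph{finite} if its norm is bounded by a natural number. \emph{Compact} means definable, closed and bounded. Intervals have endpoints in the field or at $\pm\infty$. A set is \emph{simple} if it is a finite union of points and intervals. \emph{Piecewise} means after a partition into finitely many points and intervals. A \emph{gap} is a cut with nonempty sides, no largest element on the left and no smallest element on the right. \emph{Near} a gap means on some interval that meets both sides.
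\end{notation*}

\section{Preliminaries}\label{S:2}

We use $C^1$ cell decomposition, definable choice and dimension theory as in \cite{vdD}. Let $T$ be the elementary diagram of $\mathcal R$, with a symbol for every definable function. It is a universal theory with quantifier elimination. \textit{Until the end of Section \ref{S:5}, the words ``definable'' and ``type'' refer to the language of $T$, even when a further function is present.}

\subsection{Standard parts}
Let $M\preceq N$ be models of $T$. Write $x\approx y$ if $|x-y|<\eps$ for every positive $\eps\in M$.

\begin{fact}[\cite{DL}]\label{F:st}
The convex hull $\mathcal O$ of $M$ in $N$ contains a model $M'\succeq M$ such that each $x\in\mathcal O$ has a unique $\st(x)\in M'$ with $x\approx\st(x)$.
\end{fact}

Since $M$ is cofinal in $M'$, an $M$-definable open set that contains $\st(z)$ has an $M$-definable compact subset containing a ball around $\st(z)$ with radius in $M$.

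\subsection{Definably compact groups}
Definable groups carry a definable $C^2$ group manifold structure \cite{Pi,OPP}.

\begin{fact}\label{F:groups}
Let $G$ be definably compact and definably connected.
\begin{enumerate}[(i)]
\item \cite{EO,EE} If $G$ is abelian of dimension $n$, then its o-minimal universal cover $\widetilde G$ is a torsion-free locally definable group, and the kernel of $\widetilde G\to G$ is isomorphic to $\mathbb Z^n$.
\item \cite[Cor.~6.4 and Thm.~4.4]{HPP2} The commutator subgroup $G'$ is definable, definably connected and semisimple, and $G$ is the almost direct product of $G'$ and $Z(G)^0$. The group $G'$ is definably isomorphic to a semialgebraic group defined over $\Ralg$.
\item \cite{BOPP,HPP1} In a saturated model, $G^{00}$ is divisible and $G/G^{00}$ is a compact Lie group of dimension $\dim G$.
\end{enumerate}
\end{fact}

In (ii) we have used that every definable real closed field is definably isomorphic to $R$ \cite{OPP}.

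\subsection{The Borsuk--Ulam theorem}

\begin{fact}\label{F:BU}
For $N\geq3$, every odd continuous definable map from the $N$-sphere to $R^N$ has a zero.
\end{fact}

Otherwise we would get a definable map $\mathbb P^N\to\mathbb P^{N-1}$ that is nontrivial on fundamental groups. By the comparison of definable and classical homotopy classes \cite{BO}, such a map would exist over $\mathbb R$, which is impossible.

\section{Rolle functions}\label{S:3}

\begin{dfn}\label{D:test}
Let $\omega$ be a continuous definable $1$-form on $Q$, where $Q$ is $[0,1]^d$ or $R^d$, and let $M\models T$. A \emph{test} over $M$ consists of $c_1,\dots,c_r\in M$ and continuous definable maps $h:[0,1]\to M$ and $g_i:[0,1]\to Q(M)$ such that
\[
h'+\sum_i c_i\,\omega_{g_i}(g_i')\geq0\quad\text{outside a finite set.}
\]
Its \emph{boundary} is the element $\sum_ic_i([g_i(1)]-[g_i(0)])$ of the free $M$-vector space on $Q(M)$. The form $\omega$ is \emph{unobstructed} if $h(0)\leq h(1)$ for every test over $R$ with zero boundary.
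\end{dfn}

This is a scheme of first-order conditions, so it passes to all models of $T$. Tests can be added, and multiplied by positive scalars.

It is convenient to have a form on the whole space. Let $\pi:R^d\to[0,1]^d$ act on each coordinate by the $C^1$ function that equals $0$ for $t\le0$, equals $3t^2-2t^3$ on $[0,1]$, and equals $1$ for $t\geq1$. If $\omega_0$ is unobstructed on the cube, then $\pi^*\omega_0$ is unobstructed on $R^d$.

\textit{For the rest of this section and the next, $\omega$ is a positive multiple of such a form $\pi^*\omega_0$, scaled so that $|\omega(\xi)|\leq|\xi|$.}

\begin{dfn}
Let $M\models T$ and $0\in D\subseteq M^d$. A map $F:D\to M$ with $F(0)=0$ is a \emph{Rolle function} if
\[
h(1)-h(0)+\sum_qc_qF(q)\geq0
\]
for every test over $M$ whose boundary $\sum_qc_q[q]$ is supported in $D$. If $D=M^d$, we call $(M,F)$ a \emph{Rolle structure}.
\end{dfn}

For finite $D$ this is a scheme of $T$-formulas in the points of $D$ and their values. So a Rolle function stays Rolle in elementary extensions of $M$. \emph{The Rolle functions on a fixed set $D$ form a convex set.} Since $\omega$ is unobstructed, the zero function on $\{0\}$ is Rolle.

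\begin{lem}\label{L:extend}
Every Rolle function extends to a Rolle structure on an elementary extension of $M$.
\end{lem}
\begin{proof}
By a chain argument it suffices to add one point $q$ to $D$. A test whose boundary is supported in $D\cup\{q\}$ and involves $q$ gives a lower or an upper bound for $F(q)$. The segment from $0$ to $q$ gives bounds of both kinds. Each lower bound is at most each upper bound, because a positive combination of the two tests has boundary supported in $D$.

Finitely many definable families of tests, with boundaries supported in a fixed finite set, give a definable set of lower bounds. Its supremum satisfies all these tests. Now apply compactness.
\end{proof}

Let $(M,F)$ be a Rolle structure. Tests along segments show that $F$ is $1$-Lipschitz and $C^1$, with $dF=\omega$. They also show that $F(q)$ depends only on $\pi(q)$, so $|F|\leq1$. A \emph{potential} is a function
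\[
v=h+\sum_ic_iF(g_i)\qquad(h,g_i\text{ definable},\ c_i\in M).
\]
Where $h$ and the $g_i$ are $C^1$, the differential $dv$ is definable, and $v$ satisfies the mean value inequality on segments.

Rolle structures are the models of a universal theory, so each one embeds in an existentially closed one. The next lemma is the only place where existential closedness is used.

\begin{lem}\label{L:convex}
Let $M\subseteq N$ be Rolle structures with $M$ existentially closed. Let $u_1,\dots,u_j,v$ be potentials over $M$. Suppose that $z^-,z^+\in N^n$ have the same type over $M$, that every $u_i$ vanishes at both, and that $v(z^-)<0<v(z^+)$. Then every $M$-definable set containing $z^+$ contains a point of $M^n$ at which $u_1,\dots,u_j,v$ all vanish.
\end{lem}
\begin{proof}
In a large model of $T$ containing $N$, take an automorphism $\sigma$ over $M$ with $\sigma z^-=z^+$. Let $D$ consist of $M^d$ and the finitely many points at which $F$ is evaluated in computing $u_i(z^+)$ and $v(z^+)$. Both $F$ and $\sigma F\sigma^{-1}$ are Rolle functions on $D$, and they agree on $M^d$. Computed with either one, $u_i(z^+)=0$. The value $v(z^+)$ is positive for the first and negative for the second. So some convex combination makes $u_1,\dots,u_j,v$ all vanish at $z^+$. Extend this combination by Lemma \ref{L:extend}, and use that $M$ is existentially closed.
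\end{proof}

Let $T^*$ be the set of all sentences, in the language with $F$, that hold in every existentially closed Rolle structure. We will prove that the models of $T^*$ are o-minimal.

\section{Solving equations along arcs}\label{S:4}

\textit{In this section $M$ ranges over the models of $T^*$.} A \emph{graph function} on $M^n$ is a function $u(z)=z_j-F(z_{i_1},\dots,z_{i_d})$. It is $2$-Lipschitz, and $du$ is a continuous definable form.

\subsection{Arcs}

\begin{dfn}\label{D:arc}
A \emph{presented family} is a family of sets $C_a\subseteq M^n$ given by a $T$-formula in $(a,z)$ and the vanishing of finitely many graph functions of $z$. An \emph{arc decomposition} of $C_a$ is a partition into finitely many points and images of $C^1$ maps $\gamma:I\to M^n$, where $I$ is an open interval and $\gamma_1(x)=x$, such that:
\begin{enumerate}[(1)]
\item $\gamma^{-1}(Y)$ is simple for every definable $Y$;
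\item $\gamma'=\xi\circ\gamma$ for a definable map $\xi$, the same for all the $\gamma$;
\item if $v$ is a potential and $v\circ\gamma$ is continuous on $[x_0,x_1]\subseteq I$, with derivative $\geq0$ outside a finite set, then $v(\gamma(x_0))\leq v(\gamma(x_1))$.
\end{enumerate}
The family is \emph{tame} if every $C_a$, in every model of $T^*$, has an arc decomposition. An \emph{arc} is a map $\gamma$ occurring in an arc decomposition of a member of a tame family.
\end{dfn}

The identity map of $M$ is an arc, because $F$ is Rolle. By (1) and (2), every potential $v$ has a definable function $\dot v$ with $(v\circ\gamma)'=\dot v\circ\gamma$ outside a finite set, for all $\gamma$ in the decomposition. By (3), $v\circ\gamma$ is piecewise $C^1$ and constant or strictly monotone.

\begin{lem}\label{L:IVP}
If $\gamma$ is an arc and $v$ is a potential, then $\{x:v(\gamma(x))>0\}$ is simple. In particular, $v\circ\gamma$ has the intermediate value property where it is continuous.
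\end{lem}
\begin{proof}
Otherwise $v\circ\gamma$ changes sign at a gap $p$. We may assume that near $p$ the arc lies in $Y=\{\dot v>0\}$. Let $\gamma$ belong to a decomposition of $C_a$. The function $v$ has only finitely many zeros on $C_a\cap Y$.

Suppose first that $M$ is existentially closed. By (1), the points $\gamma(x)$ converge to a single type as $x$ approaches $p$ from either side. So in an elementary extension there are $z^\pm\in C_a\cap Y$ of this type with $v(z^-)<0<v(z^+)$. By Lemma \ref{L:convex}, $v$ has zeros on $C_a\cap Y$ whose first coordinate is arbitrarily near $p$. This is a contradiction.

For general $M$, let $n(x)$ be the number of $z\in C_a\cap Y$ with $z_1=x$ and $v(z)>0$. By the first case, in an existentially closed model every set $\{x<c:n(x)\leq j\}$ is simple, for all values of the parameters in $C_a$, $Y$ and $v$. Hence $T^*$ says that these sets have suprema when nonempty. But near $p$ every arc of the decomposition lies inside or outside $Y$, and $v$ increases along those inside. So $n$ is nondecreasing near $p$, and it jumps at $p$. Again we have a contradiction.
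\end{proof}

\subsection{Systems and curves}

\begin{dfn}
A \emph{$k$-system} with parameters $b\in M^m$ and unknowns $z\in M^n$ consists of a definable open set $U\subseteq M^m\times[-C,C]^n$, with $C\in\mathbb N$, and functions $\Phi=(\Phi_1,\dots,\Phi_n)$ with $\det\partial_z\Phi\neq0$ on $U$. At most $k$ of the $\Phi_i$ are graph functions of $z$, and the others are definable and $C^1$. A \emph{solution over $b$} is a point $z\in U_b$ with $\Phi(b,z)=0$.

A \emph{$k$-curve} $V$ consists of a domain $U$, $n-1$ such functions, and a coordinate $t(z)=z_j$, such that adding the equation $t(z)=\tau$ gives a $k$-system with parameters $(b,\tau)$. Its set of solutions over $b$ is $V_b$.
\end{dfn}

All other parameters can be absorbed into $b$. Fix graph functions $u=(u_1,\dots,u_k)$. For a finite point $z$ and $A\subseteq M$, let $W$ be an $A$-definable $C^1$ cell of least dimension containing $z$, and put
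\[
\delta(z/A)=\dim(T_zW\cap\ker du).
\]
This depends only on the type of $z$ over $A$. Any other $A$-definable manifold through $z$ gives an upper bound for it. If $f$ is an $A$-definable map into $M^e$, then
\begin{equation}\label{E:delta}
\delta(z/A)\leq\delta(z/A,f(z))+e.
\end{equation}

A \emph{regular piece of rank $e$} is a definable family of manifolds $W_b$, cut out in an open set $U$ by definable $C^1$ equations, with two properties. First, these equations, some of the $u_i$, and equations fixing $e$ of the coordinates form a $k$-system on $U$. Second, on the tangent spaces of $W_b$ the unused $du_i$ are combinations of the used ones.

By cell decomposition and induction on the fibre dimension, every definable family of subsets of $[-C,C]^n$ is a finite disjoint union of regular pieces. At a generic point $z$ of $W_b$ the rank equals $\delta(z/b)$. We call $z$ a \emph{$k$-point over $A$} if $u(z)=0$ and $\delta(z/A)=0$. Such a point solves a $k$-system with parameters in $A$.

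We will prove three statements by simultaneous induction on $k$. Here are the first two.

\begin{enumerate}
\item[$(A_k)$] Let a member $C_a$ of a tame family be given with an arc decomposition, and let $\Phi$ be a $k$-system. Then
\[
\{(w,z):w\in C_a,\ z\text{ solves }\Phi\text{ over }(a,w)\}
\]
has an arc decomposition in which each arc projects into one of the given arcs. In particular, these sets form a tame family.
\smallskip
\item[$(B_k)$] Let $M\preceq N$ in the language with $F$, let $A\subseteq M$, and let $z\in N^n$ be finite with $u_1(z)=\dots=u_k(z)=0$. If $z$ and $\st(z)$ have different types over $A$, then $\delta(\st(z)/A)<\delta(z/A)$.
\end{enumerate}

\subsection{Consequences of $(A_k)$ and $(B_k)$}\label{S:cons}

\textit{In this subsection we assume $(A_k)$ and $(B_k)$.}

A $k$-system has finitely many solutions over each parameter. Applying $(A_k)$ repeatedly, we see that an arc $\gamma$, together with the lexicographic list of all solutions over $\gamma(x)$, is piecewise an arc.

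The \emph{$k$-functions over $\gamma$} form the smallest class of functions on simple sets that contains $\gamma$ and the constants and is closed under the following operations: forming tuples, composing with definable maps, restricting to and gluing over simple sets, and passing from $b(x)$ to the $j$-th solution of a $k$-system over $b(x)$. When $\gamma$ is the identity we omit ``over $\gamma$''.

Any finite tuple of $k$-functions is piecewise part of an arc extending $\gamma$. So (1), (3) and Lemma \ref{L:IVP} apply to such tuples. In particular, choosing among finitely many $k$-functions by a definable condition, or by the sign of a potential, gives a $k$-function.

\begin{lem}\label{L:IFT}
Let $(U,\Phi)$ be a $k$-system and let $K\subseteq U$ be compact. There are $L,\rho>0$, depending definably on $K$, such that for all $(b,z)\in K$:
\begin{enumerate}[(a)]
\item $|z'-z''|\leq L|\Phi(b,z')-\Phi(b,z'')|$ for all $z',z''$ within $\rho$ of $z$;
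\item if $|\Phi(b,z)|\leq\rho/L$, then there is a solution $z'$ over $b$ with $|z'-z|\leq L|\Phi(b,z)|$.
\end{enumerate}
Hence, near any solution, the solutions form the graph of a $C^1$ function of $b$.
\end{lem}
\begin{proof}
Use the coordinates $\ell(z')=\partial_z\Phi(b,z)(z'-z)$. On a ball of uniform radius we have $\|\partial_\ell\Phi-I\|\leq\frac12$. So (a) follows from the mean value inequality.

For (b), let $r=3|\Phi(b,z)|>0$ and $Q=\{|\ell|\leq r\}$. The function $\Phi_i$ is positive on the face $\ell_i=r$ and negative on the opposite face. We show by induction on $j$ that the system
\[
\Phi_1=\dots=\Phi_j=0,\qquad\ell_i=\tau_i\quad(i>j)
\]
has exactly one solution in $Q$ for each $\tau\in[-r,r]^{n-j}$, and that this solution is Lipschitz in $\tau$. Uniqueness and the Lipschitz bound again follow from the mean value inequality. For existence, the solution at stage $j$ is a continuous $k$-function of $\tau_{j+1}$ along which $\Phi_{j+1}$ changes sign. So Lemma \ref{L:IVP} applies.
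\end{proof}

Let $V$ be a $k$-curve. A \emph{branch} of $V_b$ is a continuous $k$-function $B$ from an interval to $V_b$ with $t(B(\tau))=\tau$. By $(A_k)$, the set $V_b$ is a finite union of points and branches. By Lemma \ref{L:IFT}, branches extend locally, and two branches agree on a simple set that is open and closed in their common domain. So each point of $V_b$ lies on a unique maximal branch, whose domain is an open interval.

\begin{lem}\label{L:tube}
Let $B$ be a branch of $V_b$ on a closed interval $J$. For all small $\eps>0$ and all $b'$ close enough to $b$, the set $V_{b'}$ has exactly one point over each $\tau\in J$ within $\eps$ of $B(\tau)$. These points form a branch.
\end{lem}
\begin{proof}
The distance to the complement of the domain is continuous and piecewise monotone along $B$. So $B$ stays in a compact subset of the domain, and Lemma \ref{L:IFT} gives the points and their continuity in $\tau$. They are chosen from the list of solutions by a definable condition involving $B$, so they form a $k$-function.
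\end{proof}

Given a definable family $Y_b$, call $z$ \emph{special} if it lies in $\overline{V_b}\setminus V_b$, or in the closures of both $V_b\cap Y_b$ and $V_b\setminus Y_b$.

\begin{lem}\label{L:special}\leavevmode
\begin{enumerate}[(a)]
\item A maximal branch has limits at both ends, and they lie outside $U_b$.
\item Special points are $k$-points over $b$. They all lie in a finite union $\mathcal X$ of regular pieces of rank $0$, which does not depend on $b$.
\item Let $X\subseteq[-C,C]^n$ be $A$-definable. Every point of $X\cap\{u=0\}$ is joined inside this set, by finitely many branches of $k$-curves, to a $k$-point over $A$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $t^+$ be an end of the domain of $B$. In an ultrapower $N$, let $z$ be a limit of $B(\tau)$ as $\tau\to t^+$. Then $\delta(z/M)\leq1$ and $t(z)\neq t^+=t(\st z)$. So $\delta(\st(z)/M)=0$ by $(B_k)$. Thus $\st(z)$ lies in the domain of a $k$-system over $M$ and solves it up to infinitesimals.

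By Lemma \ref{L:IFT}(b) there is a solution $z_0\approx z$. It lies in $M^n$, because the system has finitely many solutions. By (1), $B(\tau)\to z_0$. If $z_0\in U_b$, the branch would extend.

(b) For a special point $z$, an elementary extension contains $z'\in V_b$ with $z'\approx z$ whose type over $b$ differs from that of $z$. Since $\delta(z'/b)\leq1$, statement $(B_k)$ gives $\delta(z/b)=0$. The graph functions of $V$ vanish at $z$ by continuity. Being special is first order in the language with $F$, so compactness gives $\mathcal X$.

(c) We use induction on $\dim(z/A)$. Suppose $\delta(z/A)>0$. Take a regular piece $W\subseteq X$ over $A$ in which $z$ is generic. Fixing all but one of its $e$ distinguished coordinates gives a $k$-curve. All the $u_i$ vanish on the maximal branch through $z$.

Let $s$ be the distance to the complement of the domain. By (a), $s$ is not monotone on this branch. Outside an $A$-definable set $W_0\subseteq W$ of smaller dimension, $s|_W$ is $C^1$ and its derivative in the direction of the curve has locally constant sign. Hence the branch meets $W_0$, and the induction applies there.
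\end{proof}

The \emph{special values} are the $t$-coordinates of the solutions of the $k$-systems that make up $\mathcal X$. Over an interval without special values, $V_b$ is a disjoint union of branches defined on the whole interval, each of them inside or outside $Y_b$. Using finitely many sets $Y$, we can also make a given definable function monotone on each of these branches.

\subsection{Transport and bands}

The third statement says that the way in which solutions are connected cannot change at a gap.

\begin{enumerate}
\item[$(C_k)$] Let $V$ be a $k$-curve. Let $b,z_0,t_1$ be $k$-functions over an arc $\gamma$, with $z_0(x)\in V_{b(x)}$. Then the set of $x$ for which the maximal branch through $z_0(x)$ is defined at $t_1(x)$ is simple. The value of the branch there is a $k$-function over $\gamma$.
\end{enumerate}

We call this value the \emph{transport} of $z_0$ to $t_1$.

\textit{In this subsection we assume $(A_k)$, $(B_k)$ and $(C_k)$, and all $k$-functions are over a fixed arc $\gamma$.} Let $b$ be a $k$-function. A \emph{band} consists of an open interval on which $b$ is $C^1$, continuous $k$-functions $t^-<t^+$ on it, and branches $B_x$ of $V_{b(x)}$ on $(t^-(x),t^+(x))$ whose values at the midpoints form a continuous $k$-function.

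\begin{lem}\label{L:band}\leavevmode
\begin{enumerate}[(a)]
\item Apart from finitely many $x$, the family $V_{b(x)}$ is a finite disjoint union of bands and graphs of $k$-functions. Given a definable set $Y$, any band can be subdivided in this way so that each part lies inside or outside $Y$. Here $Y$ may have $k$-functions as parameters.
\item In a band, $B_x(\tau)$ is $C^1$ in $(x,\tau)$. If $\tau(x)$ is a $k$-function between $t^-$ and $t^+$, then $B_x(\tau(x))$ is a $k$-function. So are the two limits of $B_x$.
\end{enumerate}
\end{lem}
\begin{proof}
The special values are $k$-functions, and so are the solutions over them and over their midpoints. This gives the first part of (a). By $(C_k)$, $B_x(\tau(x))$ is a $k$-function. This allows us to subdivide a band, and membership in $Y$ is then tested at the midpoints. Lemma \ref{L:tube} shows that $B$ is jointly continuous, and Lemma \ref{L:IFT} shows that it is $C^1$.

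The limit of $B_x$ at $t^+(x)$ is a special point or a solution over $t^+(x)$. So it belongs to a finite list of $k$-functions. Surround the distinct members of this list by disjoint balls, and subdivide with respect to them. The last sub-band lies in exactly one ball, and this identifies the limit. The other end is the same.
\end{proof}

\subsection{The induction}

\begin{prop}\label{P:main}
The statements $(A_k)$, $(B_k)$ and $(C_k)$ hold for every $k$.
\end{prop}

\begin{proof}
Cell decomposition gives $(A_0)$ and $(C_0)$. For $(B_0)$, note that $\st(z)$ lies in the closure of every $A$-definable cell containing $z$, and that the frontier of a cell has smaller dimension. Now assume the three statements for $k$.

\medskip
\noindent\textbf{Step 1: $(A_{k+1})$.}
Write the system as $(\Phi',u)$, where $u$ is a graph function and $\Phi'$ contains at most $k$ graph functions. The domain is covered by the open sets on which a given maximal minor of $\partial_z\Phi'$ is nonzero. By property (1), it suffices to treat each of these sets separately.

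So $\Phi'$ is a $k$-curve $V$, and $u$ has nonzero derivative along it. Each maximal branch therefore carries at most one solution. In particular there are finitely many solutions over each parameter.

Let $\gamma$ be one of the given arcs, put $b(x)=(a,\gamma(x))$, and apply Lemma \ref{L:band}. On a $k$-function the zero set of $u$ is simple, and this yields arcs. A band contains a solution over $x$ exactly when $u$ has strictly opposite signs at the two limits of $B_x$. This holds on a simple set of $x$.

It remains to consider a band that contains a solution $P(x)$ over every $x$. We may assume that $u$ increases with $t$. The map $P$ is continuous, because $B$ is continuous and $u$ is strictly monotone. So $P$ is $C^1$, and implicit differentiation gives (2).

Suppose the band is subdivided, and consider the signs of $u$ on the dividing $k$-functions. They show that, piecewise in $x$, either $P$ equals one of these functions or $P$ lies in a fixed sub-band. This gives (1) for $(\gamma,P)$.

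\begin{claim}
The map $(\gamma,P)$ satisfies (3).
\end{claim}
\begin{proof}
Let $v$ be a potential as in (3). By continuity we may cut the interval into finitely many pieces and work on closed intervals inside them. Where $P$ is a $k$-function there is nothing to prove. So after subdividing, $P$ lies in a band on which $v$ is $C^1$. On this band write
\[
dv=m\,du+\eta\,dx .
\]
The coefficients $m$ and $\eta$ are definable functions of $(\gamma(x),B_x(t))$. After subdividing again, $m$ is $C^1$, we have
\[
dm=\nu\,du+\mu\,dx,
\]
and each of $\eta,\mu,\nu$ has constant sign. The derivative of $v$ along $P$ is $\eta$, so $\eta\geq0$. We must show that $v(P(x_0))\leq v(P(x_1))$ for $x_0<x_1$.

Replacing $(t,u)$ by $(-t,-u)$ reverses the sign of $\mu$ and keeps that of $\nu$. Replacing $(x,v)$ by $(-x,-v)$ does the opposite. Neither change affects $\eta$ or the goal. So assume $\mu,\nu\geq0$.

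We may assume that the two limits of $B_x$ are continuous in $x$. Then the values of $u$ at these limits are bounded away from $0$ on $[x_0,x_1]$. Subdivide with respect to balls of small constant radius around the limits. This gives two $k$-functions inside the band: a \emph{floor} on which $u<0$, and a \emph{ceiling} on which $u>0$. After cutting once more, both are continuous, and $u$ and $m$ are monotone along both.

We now join $P(x_0)$ to $P(x_1)$ by a path with at most three legs. Put $m_0=m(P(x_0))$. The first leg depends on $\nu$.
\begin{itemize}
\item If $\nu=0$, descend along $B_{x_0}$ to the floor. The function $m$ is constant on this leg, and it is nondecreasing along the floor, where $dm=\mu\,dx$.
\item If $\nu>0$, follow the level set $m=m_0$ towards larger $x$. It is a continuous $k$-function, by subdivision with respect to $\{m<m_0\}$. On it $du=-(\mu/\nu)\,dx\leq0$, so it does not meet the ceiling. Follow it until it meets the floor or reaches $x=x_1$. If it meets the floor, then $m$ increases along the floor, because the value of $m$ on the floor at $x_0$ is less than $m_0$.
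\end{itemize}
If the floor has been reached, follow it to $x=x_1$. Finally, go up $B_{x_1}$ to $P(x_1)$.

Along this path $x$ and $m$ are nondecreasing, while $u$ is first nonincreasing and then nondecreasing. Let $m_1$ be the value of $m$ where $u$ turns. Then along the whole path
\[
d(v-m_1u)=(m-m_1)\,du+\eta\,dx\geq0 .
\]
Each leg is a branch of $V$ or a $k$-function over $\gamma$, so (3) holds on it for the potential $v-m_1u$. Since $u$ vanishes at both ends of the path, the claim follows.
\end{proof}

\noindent\textbf{Step 2: $(B_{k+1})$.}
Let $z^*=\st(z)$. Write $\delta$ for the invariant defined by $u_1,\dots,u_{k+1}$ and $\delta'$ for the one defined by $u_1,\dots,u_k$. Both are taken over $A$ unless stated otherwise. Suppose that $z$ and $z^*$ have different types, but $\delta(z^*)\geq e:=\delta(z)$. By $(B_k)$,
\[
e\leq\delta(z^*)\leq\delta'(z^*)<\delta'(z)\leq e+1 .
\]
Hence $\delta(z^*)=\delta'(z^*)=e$ and $\delta'(z)=e+1$.

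Let $W$ and $W^*$ be $A$-definable cells in which $z$ and $z^*$ are generic. After shrinking $W^*$, the form $du_{k+1}$ is a combination of $du_1,\dots,du_k$ on its tangent spaces. Choose a linear map $f:N^n\to N^e$ with rational coefficients that is injective on the two $e$-dimensional spaces defining $\delta(z)$ and $\delta(z^*)$. Put $b=f(z)$.

The equations of $W^*$, some of $u_1,\dots,u_k$, and $f=b$ form a $k$-system $\Phi^*$ near $z^*$. In the same way, $W$ gives a $k$-curve $V$ through $z$ with parameter $b$. Let $s$ be the distance to $W^*$. Since $z$ is generic in $W$, we may shrink the domain of $V$, over $A$, so that along its branches $u_1,\dots,u_k$ are constant, $u_{k+1}$ is strictly monotone, and $s$ is monotone. Follow the maximal branch from $z$, in a direction in which $s$ does not increase, to its limit $y$. Then $u_{k+1}(y)\neq0$.

We claim that $y\approx z$. Otherwise, for every small positive $\eps\in M$ this half-branch contains a point $z'$ with $|z'-z|=\eps$. We have $s(z')\leq s(z)\approx0$. So $z'$ and $z$ both solve $\Phi^*$ up to infinitesimals. For small $\eps$, Lemma \ref{L:IFT}(a) gives $z'\approx z$, a contradiction. Thus $\st(y)=z^*$ and $u_{k+1}(y)\approx0$.

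By Lemma \ref{L:special}(b), $\delta'(y/Ab)=0$. So $\delta'(y)\leq e$ by \eqref{E:delta}. Now $(B_k)$ forces $y$ to have the same type over $A$ as $z^*$. In particular $y\in W^*$.

By Lemma \ref{L:special}(c), $y$ is joined inside $W^*\cap\{u_1=\dots=u_k=0\}$ to a $k$-point $y_0$ over $A$. The function $u_{k+1}$ is constant along these branches. The point $y_0$ lies in $M^n$, because $k$-systems have finitely many solutions. Therefore $u_{k+1}(y)$ belongs to $M$. It is infinitesimal, so it is zero. This contradiction proves $(B_{k+1})$.

\medskip
\noindent\textbf{Step 3: $(C_{k+1})$.}
The results of Subsection \ref{S:cons} are now available for $k+1$. Let $V$ be a $(k+1)$-curve with equations $(\Phi',u)$, where $u$ is a graph function. We may assume that $t_0:=t(z_0)<t_1$.

By Lemma \ref{L:IFT}, over a short distance the transport of a solution is the only solution in a ball around it. The distance and the radius depend definably on the solution. Hence $(C_{k+1})$ holds for transport to or from a given $(k+1)$-function $t_*$, over a suitable positive distance that is itself a $(k+1)$-function. Transports compose. So we have the following reduction:
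\begin{quote}
$(*)$ Given finitely many $(k+1)$-functions, we may assume that $[t_0(x),t_1(x)]$ contains none of their values.
\end{quote}

Cover the domain by the open sets $U'$ on which a given maximal minor of $\partial_z(\Phi',t)$ is nonzero. Let $s$ be the distance to the complement of $U'_b$. Apply $(*)$ to the special values of $V$ for these sets and functions. Then the branch $B$ through $z_0$ is defined on $[t_0,t_1]$, it lies in one set $U'$, and $s$ is monotone on it. Let $\eps$ be half the least positive value of $s$ at the solutions over $t_0$ and $t_1$. This is a $(k+1)$-function, and $s>\eps$ on $B$. Adjoin $\eps$ to $b$.

On $U'$, the equations $\Phi'=0$ and $t=\tau$ form a $k$-curve $W$ with parameters $(b,\tau)$. Let $w$ be its coordinate. The function $u$ is strictly monotone along the branches of $W$.

For $z\in V_b$ with $s(z)>\eps$, follow the branch of $W_{b,t(z)}$ from $z$ towards smaller $w$. Let $\ex(z)$ be the first point at which $s=\eps$. It exists by Lemma \ref{L:special}(a). \emph{The map $\ex$ is injective}, because $u$ has at most one zero on a branch of $W$.

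The point $\ex(z)$ is special for $W$ and the set $\{s>\eps\}$. So it lies in $\mathcal X_{b,t(z)}$, where $\mathcal X$ is given by Lemma \ref{L:special}(b). Put
\[
E_b=\{y:\ y\in\mathcal X_{b,t(y)}\cap W_{b,t(y)},\ s(y)=\eps\}.
\]
Decompose the definable part of this condition into regular pieces over $b$, using the graph functions of $W$. We have $\delta(y/b,t(y))=0$ throughout. So the pieces have rank at most $1$, and those of rank $1$ can be taken to be $k$-curves with coordinate $t$.

Apply $(*)$ to the special values of these $k$-curves, and to the $t$-coordinates of the solutions in the pieces of rank $0$. Then, over $[t_0,t_1]$, the set $E_b$ is a finite disjoint union of branches of $k$-curves, each defined on the whole interval.

Suppose that $b$ and $z\in V_b$ are $(k+1)$-functions over some arc, with $s(z)>\eps$. Then $\ex(z)$ is a $(k+1)$-function too. Indeed, consider the finitely many points of $E_b$ over $t(z)$ that have $w<w(z)$ and are transports of $z$ along $W$. The point $\ex(z)$ is the one with the largest $w$, and $(C_k)$ applies over an arc containing $b$ and $z$.

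\begin{claim}
For each fixed $x$, the map $\ex\circ B$ is one of the branches of $E_b$.
\end{claim}
\begin{proof}
It is a $(k+1)$-function of $\tau\in[t_0,t_1]$. So it agrees with each branch of $E_b$ on a simple set, and it suffices to prove that it is continuous.

Fix $\tau$ and put $z=B(\tau)$. Let $\beta$ be the branch of $W_{b,\tau}$ through $z$, on a closed interval slightly larger than $[w(\ex z),w(z)]$. For $\tau'$ near $\tau$, Lemma \ref{L:tube} gives a uniformly close branch $\beta'$ of $W_{b,\tau'}$ that contains all nearby solutions. Thus $\beta'$ contains $B(\tau')$. It also contains the point over $\tau'$ of the branch of $E_b$ through $\ex(z)$. This point is close to $\ex(z)$ and has $s=\eps$.

On the other hand, for each $\rho>0$ the function $s-\eps$ has a positive minimum on the part of $\beta$ where $w\geq w(\ex z)+\rho$. So $s>\eps$ on the corresponding part of $\beta'$ when $\tau'$ is close enough to $\tau$. Hence $\ex(B(\tau'))\to\ex(z)$.
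\end{proof}

By the claim and the injectivity of $\ex$, the transport of $z_0$ to $t_1$ is the unique solution $z_1$ over $t_1$ such that $s(z_1)>\eps$ and $\ex(z_1)$ is the transport of $\ex(z_0)$ in $E_b$. By $(C_k)$, this is a definable condition on finitely many $(k+1)$-functions. So $z_1$ is a $(k+1)$-function. This proves $(C_{k+1})$ and the proposition.
\end{proof}

\section{Primitives of definable forms in o-minimal expansions}\label{S:5}

\begin{prop}\label{P:omin}
With $\omega$ as in Section \ref{S:3}, the theory $T^*$ is model complete and its models are o-minimal.
\end{prop}
\begin{proof}
Every existential formula is equivalent to one of the form
\begin{equation}\label{E:exist}
\exists z\in X_b\ \ \big(u_1(z)=\dots=u_k(z)=0\big),
\end{equation}
where the $u_i$ are graph functions and $X_b\subseteq[-1,1]^n$ is definable. To see this, name all the terms involving $F$. The values of $F$ lie in $[-1,1]$, and its arguments can be moved into $[0,1]^d$. The remaining variables can be parametrized by $(-1,1)$.

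By Lemma \ref{L:special}(c), if \eqref{E:exist} holds then it has a witness that is a $k$-point over $b$. So by Robinson's test, model completeness follows from the next claim.

\begin{claim}
If $M\subseteq N$ are models of $T^*$, then every solution in $N$ of a $k$-system with parameters in $M$ lies in $M$.
\end{claim}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Let $P$ solve a $(k+1)$-system. As in Step 1, $P$ is a zero of $u$ on a $k$-curve $V$ over $M$. After shrinking the domain and changing a sign, $u$ has positive derivative along all of $V$. By induction, the special points of $V(N)$ for any $M$-definable set lie in $M$. So do the points of $V(N)$ over elements of $M$. It therefore suffices to show that $t(P)\in M$.

Suppose not. Choose $t_0<t(P)<t_1$ in $M$ with no special values between them, and let $B$ be the branch through $P$. Let $\tau\in M$ satisfy $t_0\leq\tau<t(P)$. The right limit $y$ of $B$ at $\tau$ lies in $M$, and $u(y)<0$. Before reaching $P$, the branch leaves the ball of radius $|u(y)|/4$ around $y$. It does so at a special point for this ball, whose $t$-coordinate lies in $M$ and strictly between $\tau$ and $t(P)$. The same argument applies on the right. Hence $t(P)$ determines a gap of $M$.

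Let $n(\tau)$ be the number of points of $V$ over $\tau$ at which $u>0$. For $\tau\in M$ it is the same in $M$ and in $N$. Computing in $N$ gives $n(\tau)<n(\tau')$ whenever $t_0<\tau<t(P)<\tau'<t_1$. Computing in $M$, Lemma \ref{L:IVP} shows that $n$ is constant near the gap. This is a contradiction.
\end{proof}

Now any subset of $M$ defined in the language with $F$ is given by \eqref{E:exist} with $b=(a,x)$, for a fixed $a$. By Lemma \ref{L:special}(c) and compactness, witnesses can be found among the solutions of finitely many $k$-systems over $(a,x)$. These solutions are $k$-functions of $x$. So the set is simple, by (1) and Lemma \ref{L:IVP}.
\end{proof}

By a \emph{primitive} of a form on $[0,1]^d$ we mean a continuous function on the cube whose differential on the open cube is that form.

\begin{thm}\label{T:int}
Let $\omega$ be a continuous $1$-form on $[0,1]^d$ definable in $\mathcal R$. Then $\omega$ has a primitive in some o-minimal expansion of an elementary extension of $\mathcal R$ if and only if it is unobstructed.
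\end{thm}
\begin{proof}
Suppose that $F$ is such a primitive. By the mean value theorem, $\omega$ is the differential of $F$ at boundary points as well. So for every test, $h+\sum_i c_iF(g_i)$ is nondecreasing. When the boundary is zero this gives $h(0)\leq h(1)$.

Conversely, suppose that $\omega$ is unobstructed, and apply Sections \ref{S:3} and \ref{S:4} to a multiple of $\pi^*\omega$. By Lemma \ref{L:extend} there is a Rolle structure, and hence an existentially closed one $(M,F)$. It expands an elementary extension of $\mathcal R$, and it is o-minimal by Proposition \ref{P:omin}. The map $\pi$ is a homeomorphism of the cube and a diffeomorphism of its interior. So a multiple of $F\circ\pi^{-1}$ is a primitive of $\omega$.
\end{proof}

\section{An isomorphism between a definably compact group and a linear algebraic group}\label{S:6}

\textit{From here on, ``definable'' refers to whichever o-minimal structure is under discussion.}

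\begin{lem}\label{L:unobs}
Let $G$ be a definably compact definably connected abelian group. Let $\theta$ be an invariant $1$-form on $G$, and let $\phi:[0,1]^d\to G$ be a definable $C^1$ map. Then $\phi^*\theta$ is unobstructed.
\end{lem}
\begin{proof}
Suppose that a test $(h,c_i,g_i)_{i\leq r}$ has zero boundary and $h(1)<h(0)$. Lift $\phi$ to $\widetilde G$. On the torsion-free group $A=\widetilde G^{\,r}\times R$, consider the invariant form $\Theta=\sum_ic_i\theta_i+dy$, where $\theta_i$ is $\theta$ on the $i$-th factor and $y$ is the last coordinate. Define a path in $A$ by
\[
\alpha(t)=\Big(\big(\phi(g_i(t))+\phi(t\,g_i(0))-\phi(t\,g_i(1))\big)_{i\leq r},\ h(t)\Big).
\]
Its first $r$ components are closed. The terms $\phi(t\,g_i(0))$ and $\phi(t\,g_i(1))$ together contribute nothing to $\Theta(\alpha')$, because the boundary is zero. Hence $\Theta(\alpha')\geq0$.

Reparametrize $\alpha$ so that it is $C^1$ on $[0,1]$. Then add $\eps t$ to its last component, where $\eps=h(0)-h(1)$. We obtain a closed $C^1$ path $\alpha$ with $\Theta(\alpha')\geq\eps>0$.

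Put $N=\dim A+2$. Let $\Lambda$ be the definable set of all $\ell>0$ for which there are intervals $[a_i,b_i]\subseteq[0,1]$, $i\leq N$, possibly degenerate or overlapping, with
\[
\sum_i(b_i-a_i)=\ell\qquad\text{and}\qquad\sum_i\big(\alpha(b_i)-\alpha(a_i)\big)=0 .
\]
Then $1\in\Lambda$.

We also have $\inf\Lambda>0$. Indeed, let $\chi$ be a definable $C^1$ function near $0\in A$ with $\chi(0)=0$ and differential $\Theta$ at $0$. The function $\chi\big(\sum_i(\alpha(b_i)-\alpha(a_i))\big)$ is $C^1$ near the compact set $\{a=b\}$. On that set it vanishes, and its derivative in each $b_i$ is at least $\eps$. So it is positive when the total length is small and positive.

We get a contradiction by showing that $\ell\in\Lambda$ implies $\ell/2\in\Lambda$. Concatenate translates of the $N$ pieces of $\alpha$, and record the parameter as a further coordinate. This gives a path $\beta:[0,\ell]\to A\times R$ from $(0,0)$ to $(0,\ell)$. For $\tau\in R^{N+1}$ with $\sum_j|\tau_j|=\ell$, cut $[0,\ell]$ into consecutive intervals of lengths $|\tau_j|$. Let $\Delta_j$ be the increment of $\beta$ on the $j$-th interval, and put
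\[
\Psi(\tau)=\sum_j\operatorname{sign}(\tau_j)\,\Delta_j .
\]
This is an odd continuous definable map on an $N$-sphere.

Suppose that $\Psi$ has no zero. Its image $Y$ is definably compact and has dimension less than $N$, and $y\neq-y$ on $Y$. Take a definable embedding $\iota:Y\to R^m$. The map $\iota(y)-\iota(-y)$ is odd and nowhere zero. Since $\dim Y<N$, its composite with a generic linear map $R^m\to R^N$ is still nowhere zero. This contradicts Fact \ref{F:BU}.

So $\Psi(\tau)=0$ for some $\tau$. The increments with $\tau_j>0$ and those with $\tau_j<0$ then have equal sums, and these two sums add up to $(0,\ell)$. Since $A$ is torsion-free, both equal $(0,\ell/2)$. The $N$ cuts divide the original intervals into at most $2N$ parts. So one of the two signs uses at most $N$ parts, and $\ell/2\in\Lambda$.
\end{proof}

\begin{prop}\label{P:torus}
Let $G$ be a definably compact definably connected abelian group of dimension $n$, definable in $\mathcal R$. In some o-minimal expansion of an elementary extension of $\mathcal R$, the group $G$ is definably isomorphic to $[0,1)^n$ with addition modulo $1$.
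\end{prop}
\begin{proof}
Finitely many translates of a large subset cover $G$ \cite[Lemma 2.4]{Pi}. So $G$ is covered by finitely many charts, each definably $C^1$ diffeomorphic to an open cube. By definable compactness, the interiors of suitable closed subcubes still cover $G$.

Apply Lemma \ref{L:unobs} and Theorem \ref{T:int} successively, to each of these subcubes and each member of a basis of the invariant forms. We obtain an o-minimal structure, with field $S$, in which the invariant form with values in the Lie algebra $\mathfrak g$ has definable primitives on a finite open cover of $G$.

On overlaps these primitives differ by locally constant functions. Since $\widetilde G$ is simply connected, they give a locally definable primitive $\log:\widetilde G\to\mathfrak g$ with $\log0=0$. It is a local diffeomorphism. It is also a homomorphism, because $x\mapsto\log(x+y)-\log x$ has zero differential.

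Let $\Gamma\cong\mathbb Z^n$ be the kernel of $\widetilde G\to G$. A nonzero linear form vanishing on $\log\Gamma$ would give a nontrivial definable homomorphism $G\to(S,+)$ with definably compact image, which is impossible. So $\log$ maps a basis of $\Gamma$ to a basis of $\mathfrak g$. We may therefore assume that $\mathfrak g=S^n$ and that $\log$ maps $\Gamma$ isomorphically onto $\mathbb Z^n$.

Choose a definably compact set $D\subseteq\widetilde G$ that maps onto $G$. There is a finite set $\Gamma_0\subseteq\Gamma$ with $\{2x:x\in D\}\subseteq D+\Gamma_0$. So $c=\max_D|\log|$ satisfies $2c\leq c+j$ for some $j\in\mathbb N$. Hence all values of $\log$ are finite, and $\log$ induces a definable homomorphism $G\to[0,1)^n$.

This homomorphism is locally injective, so it has finite kernel, and it is onto by dimension and connectedness. An element of the kernel has a representative $x\in\widetilde G$ with $\log x=0$. Some positive multiple of $x$ lies in $\Gamma$, and this multiple is therefore $0$. Since $\widetilde G$ is torsion-free, $x=0$.
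\end{proof}

\begin{thm}\label{T:groups}
There is an o-minimal expansion $\mathcal S$ of an elementary extension of $\mathcal R$ in which every definably compact group $G$ has the following properties.
\begin{enumerate}[(i)]
\item $G$ has a faithful definable linear representation.
\item If $G$ is definably connected, then it is definably isomorphic to $H(S)$ for a linear algebraic group $H$ over $\Ralg$ with $H(\mathbb R)\cong G/G^{00}$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider a chain of o-minimal structures, each an expansion of an elementary extension of its predecessors. Its union is o-minimal. So by iterating Proposition \ref{P:torus} transfinitely, we obtain $\mathcal S$ in which every definably compact definably connected abelian group is definably isomorphic to some $[0,1)^n$. This applies in particular to $SO_2(S)$. Hence every such group is definably isomorphic to $SO_2(S)^n$.

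Let $G$ be definably connected. By Fact \ref{F:groups}(ii), we may assume that $G'$ is semialgebraic over $\Ralg$. The compact semisimple Lie group $G'(\mathbb R)$ is isomorphic to a real linear algebraic group. This isomorphism is semialgebraic, because it lifts an algebraic isomorphism of the adjoint groups through two finite semialgebraic coverings. By transfer, $G'$ is definably isomorphic to $H'(S)$ for a linear algebraic group $H'$ over $\Ralg$ with $H'(\mathbb R)$ compact.

Thus $G$ is definably isomorphic to the quotient of $H'(S)\times SO_2(S)^n$ by a finite central subgroup. This subgroup consists of $\Ralg$-points. Over $\mathbb R$ the quotient has a faithful polynomial representation, whose image is compact and hence algebraic. By transfer again, $G$ is definably isomorphic to $H(S)$, with $H$ linear algebraic over $\Ralg$ and $H(\mathbb R)$ compact.

To identify $H(\mathbb R)$, we check that $G^{00}$ does not change in an o-minimal expansion. The new subgroup $G^{00}_1$ is contained in the old one. By Fact \ref{F:groups}(iii), the map $G/G^{00}_1\to G/G^{00}$ is a continuous surjection of compact Lie groups of equal dimension. Its kernel is finite and divisible, hence trivial. In the pure field the Lie quotient of $H$ is $H(\mathbb R)$ \cite{Pi2}. This proves (ii).

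For (i), induce a faithful representation of $G^0$ up to $G$.
\end{proof}

Isomorphisms of compact Lie groups are algebraic in their linear models. So we obtain the following classification.

\begin{cor}
Two definably compact definably connected groups definable in $\mathcal R$ become definably isomorphic in some o-minimal expansion of an elementary extension of $\mathcal R$ if and only if their Lie quotients are isomorphic.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AW} N.~Alon and D.~B. West, \emph{The Borsuk--Ulam theorem and bisection of necklaces}, Proc. Amer. Math. Soc. 98 (1986), 623--628.

\bibitem{BB} E.~Baro and A.~Berarducci, \emph{Topology of definable abelian groups in o-minimal structures}, arXiv:1102.2494.

\bibitem{BEP} E.~Baro, P.~E. Eleftheriou and Y.~Peterzil, \emph{Locally definable subgroups of semialgebraic groups}, arXiv:1812.10682.

\bibitem{BO} E.~Baro and M.~Otero, \emph{On o-minimal homotopy groups}, Q. J. Math. 61 (2010), 275--289.

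\bibitem{Ba} E.~Barriga, \emph{Definably compact groups definable in real closed fields. I}, arXiv:1703.08606.

\bibitem{BOPP} A.~Berarducci, M.~Otero, Y.~Peterzil and A.~Pillay, \emph{A descending chain condition for groups definable in o-minimal structures}, Ann. Pure Appl. Logic 134 (2005), 303--313.

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{DL} L.~van den Dries and A.~H. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic 60 (1995), 74--102.

\bibitem{EE} M.~J. Edmundo and P.~E. Eleftheriou, \emph{The universal covering homomorphism in o-minimal expansions of groups}, Math. Log. Q. 53 (2007), 571--582.

\bibitem{EO} M.~J. Edmundo and M.~Otero, \emph{Definably compact abelian groups}, J. Math. Log. 4 (2004), 163--180.

\bibitem{FS} A.~Fornasiero and T.~Servi, \emph{Definably complete Baire structures and Pfaffian closure}, arXiv:0803.3560.

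\bibitem{Ga} A.~Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. 125 (1996), 1--12.

\bibitem{HR} C.~R. Hobby and J.~R. Rice, \emph{A moment problem in $L_1$ approximation}, Proc. Amer. Math. Soc. 16 (1965), 665--670.

\bibitem{HPe} E.~Hrushovski and Y.~Peterzil, \emph{A question of van den Dries and a theorem of Lipshitz and Robinson; not everything is standard}, J. Symbolic Logic 72 (2007), 119--122.

\bibitem{HPP1} E.~Hrushovski, Y.~Peterzil and A.~Pillay, \emph{Groups, measures, and the NIP}, J. Amer. Math. Soc. 21 (2008), 563--596.

\bibitem{HPP2} E.~Hrushovski, Y.~Peterzil and A.~Pillay, \emph{On central extensions and definably compact groups in o-minimal structures}, J. Algebra 327 (2011), 71--106.

\bibitem{HP} E.~Hrushovski and A.~Pillay, \emph{Groups definable in local fields and pseudo-finite fields}, Israel J. Math. 85 (1994), 203--262.

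\bibitem{Kh} A.~G. Khovanskii, \emph{Fewnomials}, American Mathematical Society, 1991.

\bibitem{On} A.~Onshuus, \emph{Continuous isomorphisms between groups definable in o-minimal expansions of the real field}, arXiv:2302.04251.

\bibitem{OPP} M.~Otero, Y.~Peterzil and A.~Pillay, \emph{On groups and rings definable in o-minimal expansions of real closed fields}, Bull. London Math. Soc. 28 (1996), 7--14.

\bibitem{PS} Y.~Peterzil and S.~Starchenko, \emph{Definability of restricted theta functions and families of abelian varieties}, Duke Math. J. 162 (2013), 731--765.

\bibitem{Pi} A.~Pillay, \emph{On groups and fields definable in o-minimal structures}, J. Pure Appl. Algebra 53 (1988), 239--255.

\bibitem{Pi2} A.~Pillay, \emph{Type-definability, compact Lie groups, and o-minimality}, J. Math. Log. 4 (2004), 147--162.

\bibitem{Sp} P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. 508 (1999), 189--211.

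\bibitem{Su} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem{Wi} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996), 1051--1094.

\end{thebibliography}

\end{document}
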